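\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}\newcommand{\lv}{\mathfrak l}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\U}{\mathcal U}\newcommand{\D}{\mathcal D}
\newcommand{\x}{\mathbf x}\newcommand{\y}{\mathbf y}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\OSp}{\mathrm{OSp}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Rep}{Rep}
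\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\sgn}{sgn}

\title[Harish-Chandra bimodules of supergroups]{Harish-Chandra bimodules of the general linear and orthosymplectic supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the simple Harish-Chandra bimodules of $\GL(m|n)$ and $\OSp(m|2n)$ for arbitrary central characters. We compute their multiplicities in the principal series and their adjoint types from ordinary Kazhdan-Lusztig polynomials. The proof moves bimodules from a supergroup to a classical group through the degenerate affine walled Brauer category and its unoriented version.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The irreducible admissible representations of a complex reductive group correspond to its simple Harish-Chandra bimodules. Each of them occurs in a principal series. The equivalence of Bernstein and Gelfand \cite{BG}, which is built from a projective Verma module, identifies the multiplicities with those of Verma modules. These are values of Kazhdan-Lusztig polynomials.

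For supergroups this picture has been incomplete. We recall three pieces of it.

Firstly, the Kazhdan-Lusztig problem for category $\mathcal O$ is solved. For $\gl(m|n)$ Brundan's conjecture \cite{Br} was proved in \cite{CLW2,BLW}, and for $\mathfrak{osp}(m|2n)$ there are the theorems of \cite{CLW1,BW}. These results rest on comparisons with Lie algebras of large rank, known as super duality.

Secondly, the Bernstein-Gelfand equivalence holds when one of the two central characters is regular and strongly typical \cite{MM,CM}. When both are atypical there is no projective Verma module to build it from (compare the introduction of \cite{CoM}), so the bimodules are not governed by a block of $\mathcal O$ in this way.

Finally, there is the higher mixed Schur-Weyl duality of Sartori \cite{Sa} and Rui and Su \cite{RS}. It provides an action of the degenerate affine walled Brauer category on the functors $V^{\otimes r}\otimes V^{*\otimes t}\otimes-$. Nazarov's algebra \cite{Na} does the same in the orthosymplectic case. Sartori points out that his Lie algebra version and the superalgebra version of Rui and Su are linked by super duality.

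The goal of this paper is to use these categories to prove a super duality for Harish-Chandra bimodules, with no condition on the central characters. A bimodule $X$ of a supergroup $G$ gives a module
\begin{equation}
M_X:\ T\longmapsto \Hom_G(T,X)
\end{equation}
over the affine Brauer category, and that category remembers only the superdimension of $V$. Parabolic induction with a character of $\GL(k)$ raises the superdimension, but it does not affect eigenvalues in a prescribed range. Induction with a character of $\GL(0|k)$ undoes it. This forces both operations to preserve simplicity in that range, and lets us remove all odd directions.

The range is specified by a finite set $\Sigma\subset\C$, which we call a frame. Our first main theorem is:

\begin{theorem*}[See Theorem \ref{thm:main} and Corollary \ref{cor:KL}]
Let $G$ be a general linear or orthosymplectic supergroup. To each frame $\Sigma$ there belongs a group $G^\flat$, equal to $\GL(N)$, $\mathrm O(2N+1)$ or $\mathrm{Sp}(2N)$. To each principal series $I(\x)$ of $G$ with parameters in $\Sigma$ there belongs a $G^\flat$-bimodule $I^\flat(\x)$, induced from an explicit finite dimensional one. There is a bijection $S\mapsto S^\flat$ from a set $\mathcal S_\Sigma$ of simple Harish-Chandra bimodules of $G$ onto a finite computable set of simple Harish-Chandra bimodules of $G^\flat$, and
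\[ [I(\x):S]=[I^\flat(\x):S^\flat]. \]
Every simple Harish-Chandra bimodule of $G$ lies in $\mathcal S_\Sigma$ for all large $\Sigma$. In particular all multiplicities in the principal series of $G$ are explicit alternating sums of values of Kazhdan-Lusztig polynomials.
\end{theorem*}

These multiplicities need not distinguish the simple bimodules (Example \ref{ex}). Our second main theorem gives their size.

\begin{theorem*}[See Theorem \ref{thm:types}]
For a simple Harish-Chandra bimodule $S$, the multiplicity of every simple $G$-module in the adjoint action on $S$ is obtained from Kazhdan-Lusztig polynomials by a finite recursion.
\end{theorem*}

The classification is effective, but it is not a closed combinatorial rule. We do not compute the composition factors of $S$ over the even subalgebra, and we do not treat the strange or exceptional supergroups.

Several ideas are borrowed. Replacing an odd coordinate by a hole in a long interval comes from \cite{CLW2,BLW}. The functor $X\mapsto M_X$ is modelled on that of Arakawa and Suzuki \cite{AS}. Our product of modules is a relative of the comultiplication in \cite{BSW1}. Harish-Chandra bimodules in Deligne categories were introduced in \cite{Et} and studied in \cite{HU}. Affine Brauer actions have recently been identified with actions of 2-iquantum groups \cite{BSW2}. We use neither this, nor canonical bases, nor the Kazhdan-Lusztig theory of super category $\mathcal O$.

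\subsubsection*{Structure of the paper}
Section \ref{sec:cat} introduces the categories and the characters of their modules, and Section \ref{sec:centre} describes the centre. Section \ref{sec:HC} treats bimodules and parabolic induction. We prove the first theorem in Section \ref{sec:transfer} and the second in Section \ref{sec:calc}. Three lemmas are proved separately in Section \ref{sec:proofs}.

\section{The degenerate affine Brauer categories}\label{sec:cat}

We work over $\C$ and treat three cases together. A supergroup \emph{of type $(m|n)$} is one of the following:
\begin{enumerate}
\item[(A)] $G=\GL(V)$ with $V=\C^{m|n}$;
\item[(B)] the group $G=\OSp(2m+1|2n)$ of a supersymmetric form on $V=\C^{2m+1|2n}$;
\item[(C)] the group $G\cong\OSp(2n|2m)$ of a super skew-symmetric form on $V=\C^{2m|2n}$.
\end{enumerate}
The forms are even and non-degenerate, and the even part $G_0$ contains the full orthogonal group. In each case $\delta=\operatorname{sdim}V$ determines $m-n$. If $mn\neq0$, we write $G^-$ for the group of type $(m-1|n-1)$.

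All $G$-modules are rational, and the parity operator of $V$, which lies in $G$, is required to act on them as the parity operator. For simple objects this only fixes a choice of parity. We let $\Rep G$ be the category of finite dimensional modules, with even morphisms.

On the Lie superalgebra $\g$ we use the form $\operatorname{str}(xy)$ in case (A) and $\frac12\operatorname{str}(xy)$ otherwise. The standard weights $\varepsilon_1,\dots,\varepsilon_{m+n}$ satisfy $(\varepsilon_i,\varepsilon_i)=1$ for the $m$ even ones and $(\varepsilon_i,\varepsilon_i)=-1$ for the $n$ odd ones. The \emph{coordinates} of a weight $\lambda$ are the numbers $(\lambda,\varepsilon_i)$. The \emph{parameter} of a highest weight module is its highest weight plus $\rho$.

Let $\D$ be the general linear, orthogonal or symplectic Deligne category of dimension $\delta$. Its objects are summands of sums of \emph{words}, that is, tensor products of copies of $V$, and in case (A) also of $V^*$. Morphisms between words are spanned by Brauer diagrams. In case (A) we mark a strand $V$ by $\uparrow$ and a strand $V^*$ by $\downarrow$. Each $G$ with $\operatorname{sdim}V=\delta$ gives a tensor functor $F_G:\D\to\Rep G$. We use the following known result.

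\begin{theorem}[\cite{BS,LZ,Co}]\label{thm:cited}
The functors $F_G$ are full. Their kernels are exactly the non-zero proper tensor ideals of $\D$, and $\ker F_G\subsetneq\ker F_{G^-}$. Every morphism in $\ker F_G$ factors through an object killed by $F_G$.
\end{theorem}

Since $V$ is faithful and projective $G$-modules are injective, every projective object of $\Rep G$ is of the form $F_GR$. The projectives form the smallest non-zero thick tensor ideal of $\Rep G$. Hence their preimage is the next ideal in the chain:
\begin{equation}\label{eq:proj}
F_GR\text{ is projective}\iff F_{G^-}R=0.
\end{equation}
If $mn=0$, all objects of $\Rep G$ are projective.

Let $U=\bigoplus_kS^k\g$ be the enveloping algebra of the Lie algebra object of $\D$. It is an ind-object, and $F_GU=U(\g)$.

\begin{definition}
The category $\U$ has the objects of $\D$ and morphisms $\U(T,T')=\Hom_\D(T,T'\otimes U)$, composed as maps of free right $U$-modules. We put $Z=\Hom_\D(\mathbf 1,U)$.
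\end{definition}

Let $T=V_d\otimes\dots\otimes V_1$ be a word. Let $C_i$ be the Casimir element acting diagonally from the left on $V_i\otimes\dots\otimes V_1\otimes U$. The \emph{dots} are the endomorphisms $y_i=\frac12(C_i-C_{i-1})$ of $T$. Up to reversing the order of the factors, these are the operators of \cite{Sa,Na}, and $\U$ is the degenerate affine walled Brauer category, respectively the affine Brauer category, with the bubbles left free. We need three properties.
\begin{enumerate}
\item[(U1)] The dots commute. Crossings, cups and caps on two adjacent strands commute with the dots on the other strands.
\item[(U2)] Let $s_i$ be a crossing. Modulo multiples of the cup-cap on the same two strands, $y_{i+1}s_i-s_iy_i$ and $s_iy_{i+1}-y_is_i$ equal $1$. If the strands have opposite arrows they equal $0$ instead.
\item[(U3)] The algebra $Z$ is central in $\U$. Morphisms between words are spanned by the products $z\,p(y)\,D\,q(y)$, with $z\in Z$, $D$ a Brauer diagram, and $p,q$ polynomials.
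\end{enumerate}
The first two are relations from \cite{Sa,Na}. For (U3), note that $\Hom_\D(T,T'\otimes S^k\g)$ is spanned by Brauer diagrams with $k$ copies of the generic matrix inserted in strands and closed loops. These are the leading terms of the listed products.

A \emph{module} is a contravariant linear functor $M$ from $\U$ to finite dimensional vector spaces. We say that $M$ is a module \emph{over $G$} if it vanishes on the objects killed by $F_G$. By Theorem \ref{thm:cited} this means that $M$ factors through the category with morphism spaces $\Hom_G(F_GT,F_GT'\otimes U(\g))$.

The multiplicity $[M:M']$ of a simple module $M'$ is the multiplicity of $M'(T)$ in the $\End_\U(T)$-module $M(T)$, for any $T$ with $M'(T)\ne0$. For each $T$, only finitely many composition factors of $M$ are non-zero on $T$. The \emph{degree} of a simple module is the least length of a word on which it is non-zero.

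A \emph{letter} is a complex number, together with an arrow in case (A). The simultaneous generalized eigenspaces of $y_1,\dots,y_d$ on the spaces $M(T)$ are indexed by sequences of $d$ letters. The \emph{character} $\ch M$ is the formal sum of all such sequences, each weighted by the dimension of its eigenspace. For a set $J$ of letters, $M^J$ is the sum of the eigenspaces with all letters in $J$, and $\ch^JM$ is the corresponding part of $\ch M$. We call $M$ \emph{$J$-visible} if $M^J\neq0$.

\begin{lemma}\label{lem:lowest}
Let $M$ be a $J$-visible simple module of degree $d$. Then $M(T)=M(T)^J$ for all words $T$ of length $d$.
\end{lemma}

We prove this in Section \ref{sec:proofs}.

\begin{prop}\label{prop:indep}
Let $Z$ act on $M_1$ and $M_2$ by the same character, and suppose $\ch^JM_1=\ch^JM_2$. Then $[M_1:M]=[M_2:M]$ for every $J$-visible simple module $M$.
\end{prop}

\begin{proof}
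Let $M$ be simple of degree $d$. Choose a word $T$ of length $d$ with $M(T)\neq0$, of the form $\uparrow^r\downarrow^t$ in case (A). Diagrams with a cup act on $M(T)$ by zero. By (U1)--(U3), $M(T)$ is therefore a simple module for the degenerate affine Hecke algebra $H_d$, respectively $H_r\otimes H_t$. This module and the character of $Z$ determine $M$.

Suppose that the multiplicities differ for some $J$-visible simple module, and take one of least degree $d$. In sequences of length $d$, the visible factors of smaller degree contribute equally to $\ch^JM_1$ and $\ch^JM_2$. Factors of larger degree and invisible factors contribute nothing. By Lemma \ref{lem:lowest}, each visible factor of degree $d$ contributes the whole character of its Hecke algebra module. Characters of simple Hecke algebra modules are linearly independent \cite[Theorem 5.3.1]{Kl}, so we have a contradiction.
\end{proof}

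\section{The centre}\label{sec:centre}

Consider a Verma module whose parameter has even coordinates $x_i$ and odd coordinates $x'_j$. Its \emph{content} is
\begin{equation}
\mu=\sum_i[x_i]-\sum_j[x'_j].
\end{equation}
This is an element of the free abelian group on $\C$ in case (A), and on $\C/\pm$ in cases (B) and (C).

\begin{lemma}\label{lem:centre}
Take Verma modules for two groups with the same $\delta$. Then $Z$ acts on them by the same character if and only if their contents agree.
\end{lemma}

\begin{proof}
By fullness, $Z$ maps onto $U(\g)^G$. The Harish-Chandra homomorphism identifies $U(\g)^G$ with the supersymmetric polynomials in the coordinates in case (A), and in their squares otherwise \cite[Chapter 13]{Mu}. This proves the claim when the two groups are equal.

It remains to see that deleting a pair $x_i=x'_j$ does not change the character of $Z$. We may choose the Borel subalgebra so that $\alpha=\varepsilon_i-\varepsilon_j$ is a simple odd root, with root vectors $e_\alpha$ and $f_\alpha$. Let $L$ be the simple module with the given parameter. Its highest weight vector $v$ is killed by both $e_\alpha$ and $f_\alpha$, so $v$ survives in the Duflo-Serganova cohomology $\ker e_\alpha/\operatorname{im}e_\alpha$ of $L$. There it is a highest weight vector for $G^-$, with the pair deleted from its parameter.

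This cohomology is a tensor functor, and it takes $F_G$ to $F_{G^-}$ (see \cite{GHSS}). So $Z$ acts on $v$ and on its class by the same scalars.
\end{proof}

We say that a module over $G$ has \emph{content $\mu$} if $Z$ acts on it as on a Verma module of $G$ with content $\mu$.

\section{Bimodules and parabolic induction}\label{sec:HC}

A \emph{bimodule} of $G$ is a $U(\g)$-bimodule with a compatible $G$-action whose differential is the adjoint action. It is \emph{Harish-Chandra} if it is finitely generated. Examples are the free bimodules $T\otimes U(\g)$ with $T\in\Rep G$.

Let $X$ be a bimodule with finite $G_0$-multiplicities. Then
\begin{equation}
M_X(T)=\Hom_G(F_GT,X)=\Hom_{\rm bimod}(F_GT\otimes U(\g),X)
\end{equation}
is a module over $G$, on which $Z$ acts through the right action on $X$. We write $\ch X$ for $\ch M_X$.

Let $W$ be a direct summand of $V$, so that $V=W\oplus V'$ in case (A). In cases (B) and (C) take $W$ isotropic and $V=W\oplus V'\oplus W^*$. The stabilizer of $W$ is a parabolic subalgebra $\p=\lv\oplus\n$ with Levi group $L=G'\times\GL(W)$. The \emph{Jacquet functor} sends a bimodule $X$ of $G$ to the bimodule
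\begin{equation}
r(X)=X/(\n^-X+X\n)
\end{equation}
of $L$. We twist both actions by the $\rho$-shift, so that parameters are preserved. The functor $r$ preserves colimits, and \emph{parabolic induction} $\Ind$ is its right adjoint. For purely even groups this is the usual normalized induction.

By the Poincar\'e-Birkhoff-Witt theorem, $r(T\otimes U(\g))=T\otimes U(\lv)$. The restriction of a word to $L$ is a sum of outer products of words. So for modules $M$ over $G'$ and $N$ over $\GL(W)$ we can define a module over $G$ by
\begin{equation}
M*N=(M\boxtimes N)\circ r .
\end{equation}
This product is exact in $M$. By adjunction, $M_X*M_{X'}=M_{\Ind(X\boxtimes X')}$.

\begin{lemma}\label{lem:shuffle}
The character of $M*N$ is the shuffle product of $\ch M$ and $\ch N$, where in cases (B) and (C) the arrows of $\ch N$ are forgotten. If $M$ and $N$ have contents $\mu$ and $\nu$, then $M*N$ has content $\mu+\nu$.
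\end{lemma}

The proof is in Section \ref{sec:proofs}.

Let $A$ and $B$ be $k$-element subsets of one coset of $\Z$ in $\C$. Let $E_A$ be the finite dimensional simple $\gl(k|0)$-module whose parameter has the set of coordinates $A$. We define the bimodule
\[ X(A,B)=\Hom_\C(E_B,E_A) \]
of $\GL(k|0)$, and in the same way a bimodule $X'(A,B)$ of $\GL(0|k)$. Their contents are $\sum_{b\in B}[b]$ and $-\sum_{b\in B}[b]$.

By Pieri's rule, the character of either bimodule is a sum over all walks from $B$ to $A$. Here a step moves one element by $\pm1$ to a vacant place. Computing the Casimir eigenvalues gives the letters of the steps:
\begin{equation}\label{eq:steps}
\begin{array}{c|cc}
&c\to c+1&c+1\to c\\\hline
X&(\uparrow,\,c+\frac12)&(\downarrow,\,-c-\frac12)\\
X'&(\downarrow,\,-c-\frac12)&(\uparrow,\,c+\frac12)
\end{array}
\end{equation}

\begin{definition}
A \emph{parameter $\x$ of type $(m|n)$} consists of $m$ even and $n$ odd pairs $(a,b)\in\C^2$ with $a-b\in\Z$. In case (B) it also includes a character of $\mathrm O(1)$.

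The \emph{principal series} $I(\x)$ is induced from the minimal Levi subgroup. The inducing bimodule is the outer product of $X(\{a\},\{b\})$ for the even pairs, $X'(\{a\},\{b\})$ for the odd pairs, and the character of $\mathrm O(1)$.
\end{definition}

Thus $\ch I(\x)$ is a shuffle product of walks of single points. In case (B) there is a further factor from $\mathrm O(1)$, which involves only the letter $0$. By Proposition \ref{prop:indep}, the order of the pairs does not affect composition multiplicities.

\begin{lemma}\label{lem:sub}
A simple Harish-Chandra bimodule of $G$ has finite $G_0$-multiplicities and embeds in a principal series.
\end{lemma}

This too is proved in Section \ref{sec:proofs}.

\begin{prop}\label{prop:simples}
Let $G$ be of type $(m|n)$.
\begin{enumerate}
\item For each simple Harish-Chandra bimodule $S$ there is a unique simple module $L(S)$ over $G$ which agrees with $M_S$ on the objects $R$ with $F_GR$ projective. We have $[X:S]=[M_X:L(S)]$.
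\item A simple module over $G$ is of the form $L(S)$ if and only if it is not a composition factor of $M_{I(\x)}$ for any $\x$ of type $(m-f|n-f)$ with $f\geq1$. It then determines $S$.
\end{enumerate}
\end{prop}

\begin{proof}
The bimodules $P\otimes U(\g)$, with $P\in\Rep G$ projective, are compact projective generators of the category of all bimodules. So bimodules are the same as contravariant functors on the full subcategory that they form.

Restriction to a full subcategory is exact. It gives a bijection between the simple functors that it does not kill and the simple functors on the subcategory. The functor $L(S)$ is a subquotient of $M_S$, so its values are finite dimensional by Lemma \ref{lem:sub}. This proves (1).

It also shows that the $L(S)$ are exactly the simple modules over $G$ that are non-zero on some $R$ with $F_GR$ projective. By \eqref{eq:proj}, the remaining ones are the simple modules over $G^-$. Composition factors of principal series of smaller type are of this kind.

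Conversely, let $M$ be a simple module over $G^-$. Take the smallest group with the same $\delta$ over which $M$ is a module. Then $M=L(S')$ for a simple bimodule $S'$ of that group. By Lemma \ref{lem:sub}, $M$ occurs in one of its principal series.
\end{proof}

\section{Transfer to classical groups}\label{sec:transfer}

From now on $G$ has type $(m|n)$.

\begin{definition}
A \emph{frame} is a non-empty finite set $\Sigma\subset\C$ whose non-empty intersections with the cosets of $\Z$ are sets of consecutive numbers. These intersections are its \emph{runs}. In cases (B) and (C) we also require $\Sigma=-\Sigma$.
\end{definition}

Let $J$ be the set of letters in \eqref{eq:steps} with $c,c+1\in\Sigma$. We write $\ch^\Sigma$ for $\ch^J$, and we say \emph{visible} for $J$-visible. In cases (B) and (C) the symmetry of $\Sigma$ makes membership in $J$ independent of the arrow. Hence Lemma \ref{lem:shuffle} also holds for $\ch^\Sigma$.

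Let $K$ be a run and $a,b\in K$. Then
\begin{gather}
\ch^\Sigma X(K,K)=\ch^\Sigma X'(K,K)=1,\label{eq:unit}\\
\ch^\Sigma X'(\{a\},\{b\})=\ch^\Sigma X(K\setminus\{a\},K\setminus\{b\}),\label{eq:hole}
\end{gather}
where $1$ denotes the empty sequence. Indeed, the walks with letters in $J$ are those that stay in $K$. The set $K$ admits no such step, which gives \eqref{eq:unit}. For \eqref{eq:hole}, follow the vacant place: it moves opposite to the element that fills it, and this interchanges the two rows of \eqref{eq:steps}.

Let $K_1,\dots,K_\ell$ be a list in which each run appears $n$ times. Put
\begin{align*}
\Phi(M)&=M*M_{X(K_1,K_1)}*\dots*M_{X(K_\ell,K_\ell)},\\
\Psi(M)&=M*M_{X'(K_1,K_1)}*\dots*M_{X'(K_\ell,K_\ell)},
\end{align*}
with the products taken from left to right. Both functors are exact. By \eqref{eq:unit}, both preserve $\ch^\Sigma$. They change the content by $+\kappa$ and $-\kappa$ respectively, where $\kappa=n\sum_{c\in\Sigma}[c]$.

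The next statement is the key step.

\begin{prop}\label{prop:key}
Let $M$ be a visible simple module over $G$ of content $\mu$. Then $\Phi(M)$ has exactly one visible composition factor $M^\flat$, and it has multiplicity one. The module $M^\flat$ has content $\mu+\kappa$ and satisfies $\ch^\Sigma M^\flat=\ch^\Sigma M$. The map $M\mapsto M^\flat$ is injective.
\end{prop}

\begin{proof}
The module $\Psi\Phi(M)$ lives over a larger supergroup with the same $\delta$ as $G$. So it is a module for the same category $\U$ as $M$. It has content $\mu$, and its $\ch^\Sigma$ equals that of $M$. By Lemma \ref{lem:centre} and Proposition \ref{prop:indep}, its only visible composition factor is $M$, with multiplicity one.

Since $\ch^\Sigma\Phi(M)\neq0$, the module $\Phi(M)$ has a visible factor. Suppose it has two, counted with multiplicity. Then it has a submodule $M_1$ such that $M_1$ and $\Phi(M)/M_1$ are both visible. Applying $\Psi$, we get a visible submodule of $\Psi\Phi(M)$ with visible quotient. This is impossible.

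The statements on content and character follow. They show that $M^\flat$ determines $\mu$ and $\ch^\Sigma M$. By Proposition \ref{prop:indep} it therefore determines $M$.
\end{proof}

Put $N=m-n+n|\Sigma|$ and let $G^\flat$ be the group of type $(N|0)$:
\[ G^\flat=\GL(N),\qquad \mathrm O(2N+1),\qquad \mathrm{Sp}(2N) \]
in cases (A), (B), (C) respectively. All its modules are projective. So $L(Y)=M_Y$ for its simple bimodules $Y$, and these are all the simple modules over $G^\flat$. We call $Y$ visible if $M_Y$ is.

A parameter is \emph{in $\Sigma$} if all entries of its pairs lie in $\Sigma$. Let $\x$ be a parameter in $\Sigma$ of type $(m-f|n-f)$, with $f\ge0$. Assign to its odd pairs $(a,b)$ distinct indices $s$ with $a,b\in K_s$, and put
\[
(A_s,B_s)=\begin{cases}(K_s\setminus\{a\},\,K_s\setminus\{b\})&\text{if $s$ is assigned to $(a,b)$},\\
(K_s,K_s)&\text{otherwise.}\end{cases}
\]

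\begin{definition}
The bimodule $I^\flat(\x)$ of $G^\flat$ is induced from the outer product of the $X(A_s,B_s)$ for $1\le s\le\ell$, the $X(\{a\},\{b\})$ for the even pairs of $\x$, and the character of $\mathrm O(1)$ in case (B).

Let $\mathcal Y_f$ be the set of visible composition factors of all the $I^\flat(\x)$, where $\x$ is in $\Sigma$ and has type $(m-f|n-f)$. We put
\[ \mathcal Y_\Sigma=\mathcal Y_0\setminus\bigcup_{f\geq1}\mathcal Y_f . \]
Let $\mathcal S_\Sigma$ be the set of simple Harish-Chandra bimodules $S$ of $G$ such that $L(S)$ is visible and its content is supported in $\Sigma$.
\end{definition}

\begin{theorem}\label{thm:main}
There is a bijection $\mathcal S_\Sigma\to\mathcal Y_\Sigma$, $S\mapsto S^\flat$, determined by $L(S)^\flat=M_{S^\flat}$. For all $S\in\mathcal S_\Sigma$ and all $\x$ in $\Sigma$ of type $(m|n)$,
\begin{equation}\label{eq:main}
[I(\x):S]=[I^\flat(\x):S^\flat],\qquad \ch^\Sigma L(S)=\ch^\Sigma S^\flat .
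\end{equation}
Every simple Harish-Chandra bimodule of $G$ lies in $\mathcal S_\Sigma$ for all sufficiently large frames $\Sigma$.
\end{theorem}

\begin{proof}
\emph{Multiplicities.} Let $\x$ be in $\Sigma$, of type $(m-f|n-f)$, and let $\mu$ be the content of $I(\x)$. Then $I^\flat(\x)$ has content $\mu+\kappa$. By \eqref{eq:unit}, \eqref{eq:hole} and Proposition \ref{prop:key},
\[
\ch^\Sigma I^\flat(\x)=\ch^\Sigma I(\x)=\sum_M\,[M_{I(\x)}:M]\,\ch^\Sigma M^\flat .
\]
The sum runs over the visible composition factors $M$, and only finitely many contribute in each length.

We apply Proposition \ref{prop:indep} to $M_{I^\flat(\x)}$ and to the direct sum of the $M^\flat$ with these multiplicities. It shows that the visible factors of $M_{I^\flat(\x)}$ are exactly the $M^\flat$, and that
\begin{equation}\label{eq:mult}
[M_{I(\x)}:M]=[M_{I^\flat(\x)}:M^\flat].
\end{equation}
So $M\mapsto M^\flat$ is a bijection onto $\mathcal Y_f$ from the set of visible factors of the principal series in $\Sigma$ of type $(m-f|n-f)$.

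\emph{Parameters outside the frame.} Let $M$ be a visible simple module with content supported in $\Sigma$. Suppose that it occurs in $M_{I(\y)}$ for an arbitrary parameter $\y$. Then $\ch^\Sigma I(\y)\ne0$. So each pair $(a,b)$ of $\y$ either lies in $\Sigma$ or satisfies $a=b\notin\Sigma$.

The pairs of the second kind contribute the factor $1$ to $\ch^\Sigma I(\y)$. Their total content is zero, because the content of $M$ is supported in $\Sigma$. In particular there are equally many even and odd ones. Deleting them changes neither $\delta$, nor the content, nor $\ch^\Sigma$. By Proposition \ref{prop:indep}, $M$ also occurs in the resulting principal series, whose parameter is in $\Sigma$.

\emph{The bijection.} Let $S\in\mathcal S_\Sigma$. By Lemma \ref{lem:sub}, $L(S)$ occurs in a principal series of type $(m|n)$. By Proposition \ref{prop:simples}(2) it occurs in none of smaller type. So no pair can be deleted in the previous step, and the parameter is in $\Sigma$. Hence $L(S)^\flat$ lies in $\mathcal Y_0$ and in no other $\mathcal Y_f$.

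Conversely, an element of $\mathcal Y_\Sigma$ is $M^\flat$ for a visible factor $M$ of a principal series in $\Sigma$ of type $(m|n)$. This $M$ occurs in no principal series in $\Sigma$ of smaller type. By the previous step it occurs in none of smaller type at all. So $M=L(S)$ for a unique $S$, and $S\in\mathcal S_\Sigma$.

Now \eqref{eq:main} follows from \eqref{eq:mult} and Propositions \ref{prop:simples}(1) and \ref{prop:key}. Finally, any simple $S$ embeds in some $I(\x)$. It lies in $\mathcal S_\Sigma$ as soon as $\x$ is in $\Sigma$ and $J$ contains the letters of one sequence occurring in $\ch L(S)$.
\end{proof}

\section{Multiplicity and character calculus}\label{sec:calc}

We recall the classical theory for $G^\flat$; see \cite{BG}, together with \cite{BB,BK,So}. Write a parameter $\y$ of type $(N|0)$ as a pair of weights $(\lambda,\nu)$, with coordinates $a_i$ and $b_i$. Parameters are taken up to the diagonal action of the Weyl group.

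The simple bimodules are the $Y(\y)$, where $Y(\y)$ is the factor of $I(\y)$ containing the $G^\flat$-type with extremal weight $\lambda-\nu$. The classes of the $I(\y)$ form a basis of the Grothendieck group. If $\nu$ is dominant and $\lambda'$ is lowest in its orbit under the stabilizer of $\nu$, then
\begin{equation}\label{eq:BG}
[I(\lambda,\nu):Y(\lambda',\nu)]=[\Delta(\lambda):L(\lambda')].
\end{equation}
Here $\Delta(\lambda)$ and $L(\lambda')$ are the Verma module and the simple module with these parameters. The right hand side is the value at $1$ of a Kazhdan-Lusztig polynomial of the integral Weyl group, or zero. In case (B) the element $-1\in G^\flat$ must act on both bimodules by the same sign, and otherwise the multiplicity is zero.

Let $w=(w_s)$ be a tuple of bijections $w_s:B_s\to A_s$. Let $\sgn w$ be the product of their signs, taken relative to the increasing bijections. Let $\x_w$ be the parameter of type $(N|0)$ obtained from $\x$ by replacing all odd pairs by the even pairs $(w_s(c),c)$, for $1\le s\le\ell$ and $c\in B_s$. Weyl's character formula for the finite dimensional bimodules $X(A_s,B_s)$ gives
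\begin{equation}\label{eq:weyl}
[I^\flat(\x)]=\sum_w\sgn(w)\,[I(\x_w)] .
\end{equation}

\begin{corollary}\label{cor:KL}
For $S\in\mathcal S_\Sigma$ and $\x$ in $\Sigma$ of type $(m|n)$,
\[ [I(\x):S]=\sum_w\sgn(w)\,[I(\x_w):S^\flat], \]
and each term is given by \eqref{eq:BG}. If $[S^\flat]=\sum_\y c_\y[I(\y)]$, then
\[ \ch^\Sigma L(S)=\sum_\y c_\y\ch^\Sigma I(\y). \]
\end{corollary}

\begin{proof}
Combine \eqref{eq:main} and \eqref{eq:weyl}.
\end{proof}

\begin{remark}\label{rem:finite}
The set $\mathcal Y_\Sigma$ is finite and computable. There are finitely many $\x$ in $\Sigma$, and the factors of $I^\flat(\x)$ are given by \eqref{eq:BG} and \eqref{eq:weyl}. They are of the form $Y(\y)$ with $\y$ in $\Sigma$. Put $d=\sum_i|a_i-b_i|$.

In cases (A) and (C), every such $Y(\y)$ is visible. Its type with extremal weight $\lambda-\nu$ occurs in a word of length $d$, and in this length $\ch I(\y)$ involves only straight walks, which stay in $\Sigma$.

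In case (B), $Y(\y)$ has degree at most $d+2N+1$. By Lemma \ref{lem:lowest}, visibility can be read off from its character up to that length.

The labels of one $S$ for two different frames are matched by their contents, after subtracting $\kappa$, and by their characters in the lowest degree.
\end{remark}

\begin{example}\label{ex}
In case (C), the group of type $(0|1)$ is $G=\mathrm O(2)$, acting on an odd space. Let $\x$ be the odd pair $(0,0)$. Then $I(\x)=\C\oplus\det$, and these two simple bimodules have the same multiplicity in every principal series.

Take $\Sigma=\{-1,0,1\}$. Then $G^\flat=\mathrm{Sp}(4)$, and $I^\flat(\x)$ is induced from $X(\{-1,1\},\{-1,1\})$. With $\nu=(1,1)$, formula \eqref{eq:weyl} reads
\[ [I((1,1),\nu)]-[I((-1,-1),\nu)]=[Y((1,1),\nu)]+[Y((-1,1),\nu)]. \]
The two factors are $\C^\flat$ and $\det^\flat$. Accordingly, $L(\det)$ and $M_{Y((-1,1),\nu)}$ both have degree $2$, with character $(-\frac12,\frac12)$ in that length.
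\end{example}

We now turn to the adjoint action. The multiplicity of a simple $G$-module in $S$ is $\dim\Hom_G(P,S)$, where $P$ is its projective cover. Write $P=F_GR$, where $R$ is a summand of a sum of words of length at most $h$.

Let $S\subset I(\x)$. Choose a frame which contains $\pm\frac12$ and all points within $h$ steps of the entries of $\x$, and for which $S\in\mathcal S_\Sigma$. Then $\ch L(S)$ and $\ch^\Sigma L(S)$ agree in lengths at most $h$. So Corollary \ref{cor:KL} computes $\ch L(S)$ in these lengths.

\begin{theorem}\label{thm:types}
From $\ch L(S)$ in lengths at most $h$ one obtains recursively finitely many integers $c_j$ and parameters $\x_j$, for groups $G_j$ with the same $\delta$, such that
\begin{equation}\label{eq:types}
\dim\Hom_G(P,S)=\sum_jc_j\dim M_{I(\x_j)}(R).
\end{equation}
Here $\dim M_{I(\x_j)}(R)$ is a weight multiplicity of the finite dimensional module $F_{G_j}R$. The weight has coordinates $a-b$, for the pairs $(a,b)$ of $\x_j$, and in case (B) one takes the part on which $\mathrm O(1)$ acts by the given character.
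\end{theorem}

\begin{proof}
Let $\mu$ be the content of $L(S)$. Suppose that we have principal series of content $\mu$ such that
\[ \xi=[L(S)]-\sum_jc_j[M_{I(\x_j)}] \]
involves no simple module of degree less than $d$. For $d=0$ the empty sum will do.

As in the proof of Proposition \ref{prop:indep}, the part of $\xi$ in length $d$ is a virtual module for degenerate affine Hecke algebras, and we know its character. Standard modules form a $\Z$-basis of the Grothendieck group of these algebras \cite{Ze}. Their characters are shuffle products of segments $(\gamma,\gamma+1,\dots,\gamma')$.

By \eqref{eq:steps}, a segment with either arrow is the straight walk of an even pair. Given a standard module, take the even pairs of its segments and, in case (B), the trivial character of $\mathrm O(1)$. Add even and odd pairs of the form $(b,b)$ until the content is $\mu$. The resulting principal series belongs to a group with the same $\delta$. It vanishes in lengths less than $d$, and in length $d$ it has the character of the standard module.

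Subtracting an integral combination of such principal series therefore removes all simple modules of degree $d$ from $\xi$. We continue up to $d=h$. Simple modules of larger degree vanish on $R$, and $L(S)(R)=\Hom_G(P,S)$. This gives \eqref{eq:types}.

The last statement is the adjunction between $r$ and $\Ind$, applied to the free bimodule on $F_{G_j}R$.
\end{proof}

\section{Proofs}\label{sec:proofs}

It remains to prove three lemmas.

\begin{proof}[Proof of Lemma \ref{lem:lowest}]
Let $d'$ be the least length in which $M^J$ is non-zero, and put $E=\bigoplus_{|T|=d'}M(T)^J$. This space is stable under the dots and under $Z$.

Let $c:T'\to T$ insert a cup on two adjacent strands. By (U1), $M(c)$ maps $M(T)^J$ to $M(T')^J$, which is zero. Hence cups and cup-caps kill $E$.

By (U1) and (U2), the space $E+M(s_i)E$ is then stable under the dots. The sequences of letters occurring in its quotient by $E$ are sequences of $E$ with two letters interchanged. So all its letters lie in $J$, and $M(s_i)E\subset E$.

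Now consider a morphism $z\,p(y)\,D\,q(y):T'\to T$ as in (U3), with $|T'|\le|T|=d'$. Suppose $D$ has an arc joining two points of $T$. Then $D=w\,c\,D'$, where $w$ is a permutation and $c$ is a cup as above, so the morphism kills $E$. Otherwise $|T'|=d'$ and $D$ is a permutation, so the morphism preserves $E$.

Thus the submodule generated by $E$ is zero in lengths less than $d'$ and equals $E$ in length $d'$. Since $M$ is simple, this submodule is $M$. So $d=d'$ and the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:shuffle}]
Let $T=V_d\otimes\dots\otimes V_1$. Each $V_i$ has a $\p$-stable filtration whose quotients are $V'$ and one or both of $W$ and $W^*$. A choice $u$ of one quotient for each strand gives a summand $T_u$ of the restriction of $T$ to $L$. Order these choices lexicographically, starting with $V_1$.

Put $Q=U(\g)\otimes_{U(\p)}U(\lv)$, with the $\rho$-shift understood. We apply the tensor identity one strand at a time. This gives a filtration of $T\otimes Q$ whose quotients are
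\[ U(\g)\otimes_{U(\p)}(T_u\otimes U(\lv)). \]
The filtration is stable under every $C_i$. Indeed, when the $i$-th strand is added, $C_i$ preserves all $\g$-submodules. Each earlier $C_j$ acts on the previous quotients by an induced endomorphism, and so it respects the refinement.

On the quotient indexed by $u$, the operator $C_i$ is induced from the Casimir element of $\lv$ on the first $i$ strands, up to a constant independent of $i$ and $u$. Our form restricts to the chosen forms on $\g'$ and $\gl(W)$. So this Casimir element is the sum of those of the two factors.

Now take $\n^-$-coinvariants. We find that the $r(y_i)$ are simultaneously block triangular on $\bigoplus_uT_u\otimes U(\lv)$. The diagonal block of $r(y_i)$ is the dot of $G'$ or of $\GL(W)$ on strand $i$, according to the factor to which $u$ assigns that strand. Applying $M\boxtimes N$ gives the shuffle formula.

On the centre, $r$ is the Harish-Chandra homomorphism $U(\g)^G\to U(\lv)^L$. A module induced from a Verma module of $\lv$ is a Verma module of $\g$ with the same parameter. Hence contents add.
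\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sub}]
Let $S$ be simple, and view it as a $\g\oplus\g$-module. It is finitely generated as a bimodule of $G_0$, so it has a simple quotient $S_0$ over $G_0$. By Frobenius reciprocity $S$ embeds in the coinduced module of $S_0$. Over the even part this module is
\[ \Lambda(\g_1\oplus\g_1)^*\otimes S_0 . \]
Hence $S$ is a Harish-Chandra bimodule of finite length for $G_0$. In particular it has finite $G_0$-multiplicities.

Let $\mathfrak m=\n^-\oplus\n\subset\g\oplus\g$, where $\n$ is now the nilradical of a Borel subalgebra. Let $\mathfrak m_0$ be its even part. By Casselman's theorem \cite{CaM}, the spaces $S/\mathfrak m_0^jS$ for $j\geq1$ are finite dimensional and non-zero. Since $\mathfrak m_0$ acts nilpotently on $\g\oplus\g$, the union
\[ S^\vee=\bigcup_j\,(S/\mathfrak m_0^jS)^* \]
is a non-zero $\g\oplus\g$-submodule of $S^*$.

The Cartan subalgebra acts locally finitely on $S^\vee$. Each generalized weight is obtained from one of finitely many weights by subtracting roots of $\mathfrak m_0$. Choose a real linear functional which is positive on all roots of $\mathfrak m$, and a generalized weight on which it is maximal. The corresponding vectors are killed by $\mathfrak m$.

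So $r(S)=S/\mathfrak mS$ is non-zero. It is finite dimensional, being a quotient of $S/\mathfrak m_0S$. A simple quotient of it is a one-dimensional bimodule of the minimal Levi subgroup, given by a parameter $\x$. By adjunction we obtain a non-zero map $S\to I(\x)$, and it is injective because $S$ is simple.
\end{proof}

\begin{thebibliography}{GHSS}
\bibitem[AS]{AS} T. Arakawa, T. Suzuki, \emph{Duality between $\mathfrak{sl}_n(\C)$ and the degenerate affine Hecke algebra}, J. Algebra 209 (1998).
\bibitem[BW]{BW} H. Bao, W. Wang, \emph{A new approach to Kazhdan-Lusztig theory of type B via quantum symmetric pairs}, Ast\'erisque 402 (2018).
\bibitem[BB]{BB} A. Beilinson, J. Bernstein, \emph{Localisation de $\g$-modules}, C. R. Acad. Sci. Paris 292 (1981).
\bibitem[BG]{BG} J. Bernstein, S. Gelfand, \emph{Tensor products of finite and infinite dimensional representations of semisimple Lie algebras}, Compositio Math. 41 (1980).
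\bibitem[Br]{Br} J. Brundan, \emph{Kazhdan-Lusztig polynomials and character formulae for the Lie superalgebra $\gl(m|n)$}, J. Amer. Math. Soc. 16 (2003).
\bibitem[BLW]{BLW} J. Brundan, I. Losev, B. Webster, \emph{Tensor product categorifications and the super Kazhdan-Lusztig conjecture}, arXiv:1310.0349.
\bibitem[BSW1]{BSW1} J. Brundan, A. Savage, B. Webster, \emph{The degenerate Heisenberg category and its Grothendieck ring}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).
\bibitem[BSW2]{BSW2} J. Brundan, A. Savage, B. Webster, \emph{Brauer and iquantum categorification}, arXiv:2610.25922.
\bibitem[BS]{BS} J. Brundan, C. Stroppel, \emph{Gradings on walled Brauer algebras and Khovanov's arc algebra}, Adv. Math. 231 (2012).
\bibitem[BK]{BK} J.-L. Brylinski, M. Kashiwara, \emph{Kazhdan-Lusztig conjecture and holonomic systems}, Invent. Math. 64 (1981).
\bibitem[CaM]{CaM} W. Casselman, D. Mili\v{c}i\'c, \emph{Asymptotic behavior of matrix coefficients of admissible representations}, Duke Math. J. 49 (1982).
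\bibitem[CM]{CM} C.-W. Chen, V. Mazorchuk, \emph{Simple supermodules over Lie superalgebras}, Trans. Amer. Math. Soc. 374 (2021).
\bibitem[CLW1]{CLW1} S.-J. Cheng, N. Lam, W. Wang, \emph{Super duality and irreducible characters of ortho-symplectic Lie superalgebras}, Invent. Math. 183 (2011).
\bibitem[CLW2]{CLW2} S.-J. Cheng, N. Lam, W. Wang, \emph{Brundan-Kazhdan-Lusztig conjecture for general linear Lie superalgebras}, arXiv:1203.0092.
\bibitem[Co]{Co} K. Coulembier, \emph{Tensor ideals, Deligne categories and invariant theory}, arXiv:1712.06248.
\bibitem[CoM]{CoM} K. Coulembier, I. Musson, \emph{The primitive spectrum for $\gl(m|n)$}, arXiv:1409.2532.
\bibitem[Et]{Et} P. Etingof, \emph{Representation theory in complex rank, II}, Adv. Math. 300 (2016).
\bibitem[GHSS]{GHSS} M. Gorelik, C. Hoyt, V. Serganova, A. Sherman, \emph{The Duflo-Serganova functor, vingt ans apr\`es}, J. Indian Inst. Sci. 102 (2022).
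\bibitem[HU]{HU} S. Hu, A. Utiralova, \emph{Harish-Chandra bimodules of finite $K$-type in Deligne categories}, arXiv:2107.03173.
\bibitem[Kl]{Kl} A. Kleshchev, \emph{Linear and projective representations of symmetric groups}, Cambridge Univ. Press, 2005.
\bibitem[LZ]{LZ} G. Lehrer, R. Zhang, \emph{The first fundamental theorem of invariant theory for the orthosymplectic supergroup}, Comm. Math. Phys. 349 (2017).
\bibitem[MM]{MM} V. Mazorchuk, V. Miemietz, \emph{Serre functors for Lie algebras and superalgebras}, Ann. Inst. Fourier 62 (2012).
\bibitem[Mu]{Mu} I. Musson, \emph{Lie superalgebras and enveloping algebras}, Amer. Math. Soc., 2012.
\bibitem[Na]{Na} M. Nazarov, \emph{Young's orthogonal form for Brauer's centralizer algebra}, J. Algebra 182 (1996).
\bibitem[RS]{RS} H. Rui, Y. Su, \emph{Affine walled Brauer algebras and super Schur-Weyl duality}, arXiv:1305.0450.
\bibitem[Sa]{Sa} A. Sartori, \emph{The degenerate affine walled Brauer algebra}, J. Algebra 417 (2014).
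\bibitem[So]{So} W. Soergel, \emph{Kategorie $\mathcal O$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. 3 (1990).
\bibitem[Ze]{Ze} A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'Ec. Norm. Sup\'er. 13 (1980).
\end{thebibliography}

\end{document}
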